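\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\def\R{\mathbf{R}}
\def\Z{\mathbf{Z}}
\def\bs{\backslash}
\def\eps{\varepsilon}
\def\phi{\varphi}
\def\Wh{\widehat{W}_a}
\def\Sg{\mathfrak{S}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ad}{Ad}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title[Whittaker integrals and $L^p$ norms]
{Archimedean integrals of powers of Whittaker functions,
and $L^p$ norms of cusp forms on $GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we find the exact growth exponent of the $L^p$ norm of an
individual Hecke--Maass cusp form on $GL_n$, for large $n$ and for $p$ in an
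interval above $2$. If $\phi$ has $L^2$ norm one and spectral parameter of length
$T$, then
\[
\|\phi\|_p=T^{\frac{n^3-n}{6}(\frac12-\frac1p)-\frac{n(n-1)}{4}+o(1)}
\,L(1,\phi,\Ad)^{-1/2}.
\]
We prove this for $2+C/n\le p\le 2+1/(2\sqrt n)$, with $C$ absolute, provided the
direction of the spectral parameter stays away from a hypersurface. For an open
set of directions, we prove it for $2+C/n\le p\le 3$. The results are
unconditional.

The local input is the order of magnitude of the Mellin transforms of $|W|^p$,
where $W$ is a class one Whittaker function. For $p=2$, one such transform is the
archimedean zeta integral on $GL_n\times GL_n$. We pass to $p>2$ by way of a rank
inequality for Jacobi matrices, which controls the caustics of $W$ without
classifying them.
\end{abstract}
\maketitle

\section*{Introduction}

This paper concerns the size of class one Whittaker functions with large spectral
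parameter, and the size of the cusp forms that are built from them.

Let $\phi$ be a Hecke--Maass cusp form for $GL_n(\Z)$, with $\|\phi\|_2=1$ and
Laplace eigenvalue $(n^3-n)/24+T^2/2$, and let $W$ be its Whittaker function. The
archimedean zeta integral on $GL_n\times GL_n$ is a Mellin transform of $|W|^2$.
Stade \cite{St} proved that it equals the local $L$-factor, as Bump had
conjectured. Ishii and Stade \cite{IS} gave a simpler proof and treated
$SO_{2n+1}\times GL_m$, and they have recently studied the other classical groups
\cite{IS2}. In analytic number theory, the formula for $GL_n\times GL_n$ is what
connects the Fourier expansion of $\phi$ with its $L^2$ norm. One would like to know
the other $L^p$ norms of $\phi$ as well. These involve higher powers of $|W|$, whose
integrals are not known in closed form.

Let us recall the state of this problem. For $n=2$ it goes back to Iwaniec and
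Sarnak \cite{IwS}, and an essentially optimal bound for $p=4$ is given in a preprint
of Ki \cite{Ki}. In higher rank, Marshall \cite{Ma} has proved $L^p$ bounds on compact
quotients, and Blomer and Maga \cite{BM} have improved the local sup norm bound on
compact sets. Brumley and Templier \cite{BT} discovered that, for large $n$, the cusp
dominates. Using Stade's formula, they showed that
$\|\phi\|_\infty\gg T^{n(n-1)(n-2)/12-\eps}$ for parameters away from the walls. In
the other direction, Blomer, Harcos, and Maga \cite{BHM} proved a global bound of the
form $\|\phi\|_\infty\ll T^{n^3/8+O(n^2)}$. We know of no published determination of
the exponent of $\|\phi\|_p$ in this family, for any $n\ge3$ and any $p>2$.

There are two obstacles. First, $W$ is an oscillatory integral, and it is
exceptionally large along its caustics. These were described in \cite{BT} for $n=3$,
but for large $n$ they include singularities of high corank, for which there is no
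classification. Second, the usual Fourier expansion of $\phi$ can have a great many
significant terms, even high in the cusp.

We show here that both obstacles can be overcome for a range of $p$. Put
\[
e_n(p)=\frac{n^3-n}{6}\Bigl(\frac12-\frac1p\Bigr)-\frac{n(n-1)}4,
\]
which is positive exactly when $p>2+6/(n-2)$. Write the spectral parameter of $\phi$
as $iT\mu$, with $|\mu|=1$. Our main result, Theorem \ref{main}, is that
\begin{align}\label{intro}
T^{e_n(p)}\ll L(1,\phi,\Ad)^{1/2}\,\|\phi\|_p\ll T^{e_n(p)+\eps}
\end{align}
in each of the following situations, where $C$ is an absolute constant:
\begin{itemize}
\item[(1)] $2+C/n\le p\le 2+1/(2\sqrt n)$, and $\mu$ lies in any fixed compact set
disjoint from a certain algebraic hypersurface;
\item[(2)] $2+C/n\le p\le3$, and $\mu$ lies in any fixed compact subset of a certain
nonempty open set.
\end{itemize}
The estimate holds for every such form, and it assumes neither the Ramanujan
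conjecture nor any hypothesis on $L$-functions. It follows that
$\|\phi\|_p=T^{e_n(p)+o(1)}$ for a set of forms of density one, when $p$ is in the
first range. It also follows that, for large $n$,
\[
\|\phi\|_3=T^{n(n-1)(n-8)/36+o(1)}
\]
for a positive proportion of all forms.

We stress the limits of these results. Both ranges are empty unless $n$ is large, and
we do not reach $p=4$ or $p=\infty$. The lower bound in (\ref{intro}) is an easy
adaptation of the argument of \cite{BT}, to which we also owe the idea of studying $W$
through the isospectral manifold of the Toda lattice. What is new is the matching upper
bound.

The paper is arranged as follows. In Section 1 we recall the facts that we need about
class one Whittaker functions and the Toda lattice, and we prove a rank inequality for
the second variations of the eigenvalues of a Jacobi matrix.

In Section 2 we deduce that the caustics have no effect on the local $L^p$ norms of
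$W$. This gives the order of magnitude of the Mellin transforms of $|W|^p$.

In Section 3 we prove (\ref{intro}). Here we use a Fourier expansion that starts from a
simple root near the middle of the Dynkin diagram and proceeds toward both ends.

Finally, in an appendix, we prove a stronger rank inequality for widely separated
parameters. This is what yields situation (2).

\section{Whittaker functions and Jacobi matrices}

In this section, we record some consequences of the formula for the archimedean zeta
integral on $GL_n\times GL_n$. We then study the geometry of the differential equations
satisfied by Whittaker functions.

\subsection{Class one Whittaker functions}

Let $X$ be the group of upper triangular unipotent matrices in $GL_n(\R)$. We identify
$y=(y_1,\dots,y_{n-1})\in(\R_+)^{n-1}$ with the matrix ${\rm diag}(t_1,\dots,t_n)$,
taken modulo scalars, for which $y_i=t_i/t_{i+1}$. We put
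\[
\delta(y)=\prod_i y_i^{i(n-i)},\qquad D(y)=\prod_i y_i^{i},\qquad
d^\times y=\prod_i\frac{dy_i}{y_i},\qquad N=\frac{n(n-1)}2 .
\]
The {\it unit box} with center $y^0$ is $B=\{y: |\log(y_i/y_i^0)|\le1\mbox{ for all }i\}$,
and $2B$ is defined likewise, with $2$ in place of $1$. Let
\[
\mathcal S=\Bigl\{\mu\in\R^n:\ \mu_1>\dots>\mu_n,\ \sum\mu_j=0,\ \sum\mu_j^2=1\Bigr\}.
\]
Throughout, $a=iT\mu$, where $T$ is large and $\mu$ lies in a fixed compact set
$\Omega\subset\mathcal S$. Implied constants may depend on $n$, $p$, $\Omega$, and on
fixed parameters such as $\eps$ and $A$. The value of $\eps>0$ may change from line to
line.

Let $W_a(y)=\delta(y)^{1/2}\Wh(y)$ be the class one Whittaker function, normalized as in
\cite[\S1.2]{IS}. Write $\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$. By \cite{St} and
\cite[\S2.2]{IS}, there is a constant $c_n>0$ such that
\begin{align}\label{stade}
\int|\Wh(y)|^2D(y)^s\,d^\times y
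=\frac{c_n}{\Gamma_\R(ns)}\prod_{1\le j,k\le n}\Gamma_\R(s+a_j-a_k).
\end{align}
This holds for all $s>0$, by Landau's theorem on Mellin transforms of positive functions.
In the variables $q_i=\log t_i$, we also have the Casimir equation
\begin{align}\label{casimir}
\sum_i\partial_{q_i}^2\Wh=\Bigl(8\pi^2\sum_i y_i^2-T^2\Bigr)\Wh .
\end{align}
We set $G_a=\prod_{j<k}|\Gamma_\R(a_j-a_k)|$.

\begin{prop}\label{basic}
There are positive constants $c_0,C_0,C_1$ with the following properties.
\begin{itemize}
\item[(1)] For fixed $s>0$ and any unit box $B$,
$\ \|\Wh\|_{L^2(2B)}\ll G_a\,(T^N/D(y^0))^{s}$.
\item[(2)] If $Y=\max_i y_i^0\ge C_0T$, then
$\sup_B|\Wh|\ll e^{-c_0Y}\|\Wh\|_{L^2(2B)}$.
\item[(3)] The integral of $|\Wh|^2$ over the set where $T/C_1\le y_i\le C_1T$ for all $i$
is $\gg G_a^2$.
\end{itemize}
\end{prop}

\begin{proof}
By (\ref{stade}) and Stirling's formula,
$\int|\Wh|^2(D/T^N)^s\,d^\times y\asymp G_a^2$ for each $s>0$. This gives (1).

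In the situation of (2), equation (\ref{casimir}) shows that $v=|\Wh|^2$ satisfies
$\sum\partial_{q_i}^2v\ge Y^2v$ on $2B$. The spherical means of $v$ about a point of $B$
therefore grow at least as fast as the radial solution of the corresponding equation, and
(2) follows.

For (3), consider the integral above with $s=2$. By the case $s=1$, the region
$D\le\eta T^N$ contributes $O(\eta G_a^2)$. By (1) and (2), the region
$\max y_i\ge C_0T$ contributes $o(G_a^2)$. For small fixed $\eta$, the remaining region
contributes $\gg G_a^2$, and there every $y_i$ is $\asymp T$.
\end{proof}

\subsection{The Toda equations}\label{toda}

For $c\in[0,\infty)^{n-1}$ and $(q,\xi)\in T^*\R^n$, let $J=J_c(q,\xi)$ be the symmetric
tridiagonal matrix with
\[
J_{ii}=\xi_i,\qquad J_{i,i+1}=c_ie^{q_i-q_{i+1}} .
\]
Let $\Lambda_{c,\mu}$ be the set on which $J$ has eigenvalues $\mu_1,\dots,\mu_n$. It is
the common zero set of the coefficients $p_1,\dots,p_n$ of the polynomial
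$\det(z-J)-\prod_j(z-\mu_j)$.

Put $h=1/T$. Given $y^0$, write $y_i=y_i^0e^{q_i-q_{i+1}}$ and $c_i=2\pi y_i^0/T$. The
action of the center of the enveloping algebra yields the quantum Toda equations
(cf.\ \cite{Ko})
\begin{align}\label{qtoda}
p_k(q,-ih\partial_q)\,\Wh=0\qquad(1\le k\le n).
\end{align}

Near $\Lambda_{c,\mu}$, the eigenvalues $E_1>\dots>E_n$ of $J$ are analytic functions. Let
$v_1,\dots,v_n$ be corresponding unit eigenvectors. For $f\in\R^n$, put
\[
H_f=\sum_jf_jE_j,\qquad f(J)=\sum_jf_j\,v_j\,{}^tv_j,
\]
and let $Z_f$ be the Hamiltonian vector field of $H_f$. First order perturbation theory
gives
\begin{align}\label{first}
\partial H_f/\partial J_{ii}=f(J)_{ii},\qquad
\partial H_f/\partial J_{i,i+1}=2f(J)_{i,i+1}.
\end{align}

We use the following classical facts (\cite{Mo}, \cite{DNT}). The $E_j$ Poisson commute.
If all $c_i>0$, then the numbers $w_j=v_j(1)^2$ are positive, and
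$v_j(i)=P_i(E_j)v_j(1)$ for polynomials $P_i$ of degree $i-1$ depending on $J$. Moreover,
\begin{align}\label{moser}
Z_fw_j=-2w_j\bigl(f_j-f(J)_{11}\bigr).
\end{align}
List the entries $f(J)_{11},f(J)_{12},f(J)_{22},f(J)_{23},\dots$ as
$m_0(f),m_1(f),m_2(f),\dots$. Then
\begin{align}\label{moments}
m_k(f)=\sum_jw_jf_jQ_k(E_j),\qquad \deg Q_k=k,
\end{align}
where $Q_0,Q_1,Q_2,\dots$ are the polynomials $P_1^2,P_1P_2,P_2^2,\dots$. In particular,
$dH_f=0$ forces every $m_k(f)$ to vanish, and so forces $f=0$. If some $c_i$ are zero,
then the system is a product of smaller systems of the same kind. In all cases, then, the
$dE_j$ are independent, and $\Lambda_{c,\mu}$ is a Lagrangian submanifold whose tangent
spaces are spanned by the $Z_f$.

\subsection{A rank inequality}

For $z\in\Lambda_{c,\mu}$, let $K_z$ be the kernel of the differential at $z$ of the
projection $(q,\xi)\mapsto q$ on $\Lambda_{c,\mu}$. It is a subspace of the $\xi$-space
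$\R^n$, and it is nonzero exactly at the points that give rise to caustics.

\begin{defn}
For a subspace $K\subset K_z$, let $\rk(K)$ be the dimension of the space of quadratic
forms on $K$ spanned by the restrictions of $\Hess E_1,\dots,\Hess E_n$. For
$0<\kappa\le1$, we say that $\mu$ is {\it $\kappa$-nondegenerate} if
\begin{align}\label{rank}
\rk(K)\ge\kappa\dim K
\end{align}
for all $c$, all $z\in\Lambda_{c,\mu}$, and all $K\subset K_z$.
\end{defn}

Condition (\ref{rank}) depends only on $J$ and $K$, and it makes sense for tridiagonal
matrices of any size with distinct eigenvalues. It is unchanged if we add a scalar to $J$,
or multiply $J$ by a positive number. By a {\it Jacobi matrix} we mean a real symmetric
tridiagonal matrix with every $J_{i,i+1}>0$.

\begin{lem}\label{blocks}
Suppose that $(\ref{rank})$ holds for every Jacobi matrix whose spectrum is a subset of
$\{\mu_1,\dots,\mu_n\}$. Then $\mu$ is $\kappa$-nondegenerate.
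\end{lem}

\begin{proof}
Write $J$ as a direct sum of Jacobi matrices $J_b$, so that $K_z=\bigoplus_b K_{z,b}$. Let
$K^b$ consist of the vectors of $K$ whose components of index less than $b$ vanish, and let
$K_b$ be the projection of $K^b$ to $K_{z,b}$. Then $\sum\dim K_b=\dim K$. For each $b$,
choose $\rk(K_b)$ Hessians of eigenvalues of $J_b$ that are independent on $K_b$. All the
chosen forms together are independent on $K$. Indeed, given a relation, we take the largest
$b$ that occurs in it and restrict to $K^b$, obtaining a contradiction.
\end{proof}

The following is the main result of this section.

\begin{prop}\label{generic}
Every $\mu\in\mathcal S$ outside a proper algebraic subset is
$1/(2\sqrt n)$-nondegenerate.
\end{prop}

\begin{proof}
Let $l\le n$, and let $\mathcal J$ be the manifold of $l\times l$ Jacobi matrices. It is the
quotient of $T^*\R^l$ by simultaneous translation of the $q_i$, and Hessians are taken with
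respect to its linear coordinates $J_{ii}$ and $\log J_{i,i+1}$. Put
\[
F_J=\{f\in\R^l:\ f(J)\mbox{ has zero diagonal}\}.
\]
By (\ref{first}), the map $f\mapsto Z_f$ is an isomorphism from $F_J$ onto $K_z$.

Partition $\mathcal J$ into finitely many smooth semialgebraic strata, on each of which
$\dim F_J$ is constant. By Sard's theorem, almost every point of $\R^l$ is a regular value
of the restriction of $(E_1,\dots,E_l)$ to each stratum. Let $J$ have such a point as its
spectrum. Then every tangent vector $v$ at $J$ is the sum of some $Z_g$ and a vector tangent
to the stratum of $J$.

Let $F\subset F_J$ correspond to a nonzero subspace $K\subset K_z$, and put $d=\dim K$ and
$r=\rk(K)$. For $v\in T_J\mathcal J$, consider the bilinear form
\[
\beta_v(f,f')=\Hess H_f(v,Z_{f'})\qquad(f,f'\in F).
\]

\medskip\noindent{\bf Claim.} {\it The forms $\beta_v$ span a space of dimension $r$.}

\medskip\noindent{\it Proof of Claim.}
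Suppose that $v$ is tangent to the stratum. Along a curve in the stratum with velocity $v$,
extend $f$ to a smooth section of the bundle $F_J$, with initial derivative $\dot f$. The
derivative of $H_f$ in the constant direction $s=Z_{f'}$ vanishes along this curve, since
$s$ has only $\xi$-components. Differentiating, we get
$\beta_v(f,f')+\partial_sH_{\dot f}=0$. The second term is zero, because $s$ is tangent to
the isospectral set. So $\beta_v=0$.

Now suppose that $v=Z_g$. We differentiate $\{H_f,H_g\}=0$ in the direction $Z_{f'}$, to
find that $\beta_v(f,f')=\Hess H_g(Z_f,Z_{f'})$. These are the forms that define $\rk(K)$,
and the claim is proved.

\medskip
Take $v$ to be a coordinate vector. By (\ref{first}), each form
$(f,f')\mapsto Z_{f'}m_k(f)$ is a multiple of some $\beta_v$. Let $M=\lceil d/2\rceil$, and
put
\[
F'=\{f\in F:\ m_k(f)=0\mbox{ for }k\le2M-2\}.
\]
The conditions with $k$ even hold automatically, so $\dim F'\ge d-M+1\ge d/2$. By
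(\ref{moments}), each $f\in F'$ satisfies $\sum_jw_jf_jQ(E_j)=0$ for every polynomial $Q$ of
degree at most $2M-2$. Hence, when we differentiate (\ref{moments}), the variation of $Q_k$
contributes nothing, and (\ref{moser}) gives
\[
Z_{f'}m_k(f)=-2\sum_jw_jf_jf'_j\,Q_k(E_j)\qquad(f,f'\in F',\ k\le2M-2).
\]
So the symmetric forms $\sum_jw_jf_jf_j'E_j^k$, for $0\le k\le2M-2$, span a space of
dimension at most $r$ on $F'$. The first of them is positive definite, so $r\ge1$.

Orthogonality to a given vector, for all of these forms at once, imposes at most $r$ linear
conditions. We can therefore choose, one after another, at least $d/(2r)$ nonzero vectors of
$F'$ that are pairwise orthogonal for all of these forms. To each such vector $f$ we attach
the span of the vectors
\[
(E_j^kf_j)_{1\le j\le l}\qquad(0\le k<M).
\]
These subspaces of $\R^l$ are mutually orthogonal with respect to the weights $w_j$. Each
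has dimension $M$, because a nonzero $f$ with $2M-1$ vanishing moments has at least $2M$
nonzero entries. Thus $l\ge Md/(2r)\ge d^2/(4r)$, and
\[
r\ge\max\Bigl(1,\frac{d^2}{4n}\Bigr)\ge\frac d{2\sqrt n}.
\]

We have shown that the spectra of those Jacobi matrices for which (\ref{rank}) fails, with
$\kappa=1/(2\sqrt n)$, form a null set in $\R^l$. This set is semialgebraic, and it is
invariant under simultaneous translation and under dilation. The $\mu\in\mathcal S$ that have
a subtuple in such a set therefore form a semialgebraic null subset of $\mathcal S$. Lemma
\ref{blocks} completes the proof.
\end{proof}

\section{Archimedean integrals of powers of Whittaker functions}

In this section, we show that the local $L^p$ norms of $\Wh$ are bounded by its local $L^2$
norms, when $\mu$ is $\kappa$-nondegenerate and $p<2+\kappa$.

\subsection{Two lemmas}

We need some standard properties of the sets definable in the o-minimal structure
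$\R_{\rm an}$ (\cite{DM}, \cite{YC}). Definable choice is available, and definable maps are
differentiable outside sets of lower dimension. In a definable family, the number of
connected components is bounded. Consequently, by the Cauchy--Crofton formula, the members of
a definable family of sets of dimension at most $n$, all lying in one ball, have uniformly
bounded $n$-dimensional volume.

\begin{lem}\label{det}
Let $H(t,\tau)$ be a real analytic family of symmetric $d\times d$ matrices, defined for
$t\in\R^n$ near $0$ and for a parameter $\tau$ near $\tau_0$, with $H(0,\tau_0)=0$. Suppose
that, on every subspace $K\subset\R^d$, the forms $\partial_{t_i}H(0,\tau_0)$ span a space of
dimension at least $\kappa\dim K$. Then there is a neighborhood $U$ of $0$ such that, for
$0<b<\kappa$,
\[
\int_U|\det H(t,\tau)|^{-b}\,dt\ll1
\]
uniformly for $\tau$ near $\tau_0$.
\end{lem}

\begin{proof}
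For an orthonormal basis $e_1,\dots,e_d$, consider the covectors
$\ell_{ik}=\langle e_i,(d_tH)e_k\rangle$. Put $r_j=\lceil\kappa j\rceil$. At $(0,\tau_0)$, the
hypothesis lets us choose $r_d$ independent covectors among the $\ell_{ik}$, in such a way
that for each $j$ the first $r_j$ of them have $i,k\le j$. By continuity and the compactness
of $O(d)$, there is such a choice whose wedge product has norm $\gg1$, for every basis and
every $(t,\tau)$ in a small neighborhood of $(0,\tau_0)$.

Now take $e_i=e_i(t,\tau)$ to be a definable eigenbasis of $H$, with eigenvalues
$|\lambda_1|\le\dots\le|\lambda_d|$. We may assume that these are at most $1$. Given
$0<\eta_1\le\dots\le\eta_d\le1$, let $U_\eta$ be the set of $t\in U$ where
$|\lambda_i|\le\eta_i$ for all $i$. On $U_\eta$, the map $\Theta=(e_i,\lambda_i/\eta_i)_i$ is
bounded. Its graph belongs to a definable family, and so has volume $O(1)$. Therefore
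$\int_{U_\eta}\|\wedge^{r_d}d\Theta\|\,dt\ll1$.

On the other hand, differentiating $He_k=\lambda_ke_k$ gives, almost everywhere,
\[
\ell_{kk}=d\lambda_k,\qquad
\ell_{ik}=(\lambda_k-\lambda_i)\langle e_i,de_k\rangle\quad(i\ne k).
\]
So if $i,k\le j$, then $\ell_{ik}/\eta_j$ is a combination of components of $d\Theta$ with
bounded coefficients. It follows that
\[
\|\wedge^{r_d}d\Theta\|\gg\prod_j\eta_j^{-(r_j-r_{j-1})}\ge\prod_j\eta_j^{-\kappa},
\]
the last step by partial summation. Thus $U_\eta$ has measure $\ll\prod\eta_j^\kappa$. Summing
over dyadic values of the $\eta_j$ proves the lemma.
\end{proof}

The next lemma compares an oscillatory integral with a pushforward measure. The relation
between such measures and negative powers of the Jacobian is well known; see \cite{GHS}.

\begin{lem}\label{osc}
Let $U\subset\R^d$ be a ball. Let $S$ (real valued) and $b$ range over bounded subsets of
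$C^\infty(\overline U)$, with $b$ supported in a fixed compact subset of $U$. Suppose that each
point has $O(1)$ preimages under $\nabla S$ at which $\det S''\ne0$. Put
\[
u(q)=h^{-d/2}\int_U e^{i(q\cdot\xi-S(\xi))/h}\,b(\xi)\,d\xi .
\]
Then, for $p>2$ and small $h$, we have $\int_{\R^d}|u|^p\,dq\ll\int_U|\det S''|^{2-p}\,d\xi$.
\end{lem}

\begin{proof}
We may assume that the right hand side is finite. Insert a smooth partition of unity
$\sum_{k\in\Z^d}\chi(\xi/\sqrt h-k)=1$, and apply Taylor's formula to $S$. With
$q_k=\nabla S(\sqrt h\,k)$, we get
\[
u(q)=\sum_ke^{ik\cdot q/\sqrt h}\,F_k\Bigl(\frac{q-q_k}{\sqrt h}\Bigr),
\]
where the $F_k$ lie in a bounded subset of the Schwartz space. Put
\[
\sigma_k(q)=\bigl(1+|q-q_k|/\sqrt h\bigr)^{-d-1},\qquad \sigma=\sum_k\sigma_k ,
\]
the sum being over the $k$ that occur. Then $|u|\ll\sigma$, and $\sigma$ varies by a bounded
factor on any cube of side $\sqrt h$. Majorize such a cube, with center $q$, by a smooth bump
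function, and integrate by parts. We find that the mean of $|u|^2$ over the cube is
\[
\ll\sum_{k,k'}\sigma_k(q)\sigma_{k'}(q)(1+|k-k'|)^{-d-1}\ll\sigma(q).
\]
Hence $\int|u|^p\ll\int\sigma^{p-1}$.

Let $\varrho$ be the density of the pushforward of Lebesgue measure on $U$ under $\nabla S$.
Then $\sigma$ is bounded by a constant times the convolution of $\varrho$ with
$h^{-d/2}(1+|q|/\sqrt h)^{-d-1}$. So $\int\sigma^{p-1}\ll\int\varrho^{p-1}$. Finally,
$\varrho$ is a sum of $O(1)$ values of $|\det S''|^{-1}$, and a change of variables gives the
result.
\end{proof}

\subsection{Mellin transforms of $|W|^p$}

From now on we assume that every $\mu\in\Omega$ is $\kappa$-nondegenerate.

\begin{prop}\label{local}
For $2\le p<2+\kappa$ and every unit box $B$, we have
\[
\|\Wh\|_{L^p(B)}\ll\|\Wh\|_{L^2(2B)} .
\]
For $p=2+\kappa$, the same holds with an extra factor of $T^\eps$.
\end{prop}

\begin{proof}
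By Proposition \ref{basic} (2), we may assume that $\max y_i^0\le C_0T$. Then (\ref{casimir})
gives $\sup_B|\Wh|\ll T^n\|\Wh\|_{L^2(2B)}$, so the second assertion follows from the first.
Let $2<p<2+\kappa$.

We use the notation of Section \ref{toda}. The parameter $\tau=(c,\mu)$ lies in a compact set.
Let $u$ be $\Wh/\|\Wh\|_{L^2(2B)}$, regarded as a function of $q\in\R^n$ and multiplied by a
fixed cutoff. We take the cutoff to be supported over $2B$, and equal to $1$ near a compact set
that projects onto $B$. We use the semiclassical calculus \cite{Zw} over the region where the
cutoff equals $1$. There, by (\ref{casimir}) and (\ref{qtoda}), $u$ is microlocally
$O(h^\infty)$ away from $\Lambda_\tau$, including at fiber infinity. By compactness, it is
enough to fix $\tau_0$ and $z_0\in\Lambda_{\tau_0}$, and to prove that $\|Au\|_p\ll1$ for
$\tau$ near $\tau_0$, where $A$ is a pseudodifferential cutoff to a small neighborhood of
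$z_0$.

After a rotation, write $q=(q',q'')$ and $\xi=(\xi',\xi'')$, where $K_{z_0}$ is the
$\xi''$-space, of dimension $d$, say. Since $\Lambda_\tau$ is Lagrangian, it is given near
$z_0$ by
\[
q''=\partial_{\xi''}S,\qquad \xi'=-\partial_{q'}S,
\]
where $S=S_\tau(q',\xi'')$ is analytic in all variables, including $\tau$. At $(z_0,\tau_0)$ we
have $S_{\xi''\xi''}=0$ and $S_{q'\xi''}=0$.

We first show that
\begin{align}\label{lagr}
Au(q)=h^{-d/2}\int e^{i(q''\cdot\xi''-S(q',\xi''))/h}\,b(q',\xi'')\,d\xi''+O(h^\infty),
\end{align}
where $b$ has small support and is bounded in $C^\infty$. The argument is standard. The $dp_k$
are independent, so any symbol vanishing on $\Lambda_\tau$ is a combination of the $p_k$. Thus,
if a compactly microsupported operator $A_1$ of order zero has such a principal symbol, then
(\ref{qtoda}) gives $A_1u=hA_2u+O(h^\infty)$, with $A_2$ of order zero and with no larger
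microsupport. By iteration, any product of $l$ of the operators with symbols
$q_i''-\partial_{\xi_i''}S$ and $\xi_i'+\partial_{q_i'}S$ takes $Au$ to a function of $L^2$
norm $O(h^l)$. Let $b$ be $e^{iS/h}$ times the semiclassical Fourier transform of $Au$ in
$q''$. These operators act on $b$ as $ih\partial_{\xi_i''}$ and $-ih\partial_{q_i'}$, so all
derivatives of $b$ are bounded. This proves (\ref{lagr}), and it settles the case $d=0$.

Next, $H_g(q',\partial_{\xi''}S,-\partial_{q'}S,\xi'')$ is constant for every $g$. We
differentiate twice in $\xi''$ at $(z_0,\tau_0)$, and obtain
\[
\Hess H_g|_{K_{z_0}}
=\bigl(\partial_{\xi'}H_g\cdot\partial_{q'}-\partial_{q''}H_g\cdot\partial_{\xi''}\bigr)
S_{\xi''\xi''}.
\]
By (\ref{rank}), then, the matrix $S_{\xi''\xi''}$ satisfies the hypothesis of Lemma \ref{det},
with $t=(q',\xi'')$. Apply Lemma \ref{osc} for each $q'$; its hypothesis on preimages holds by
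definability. Integrating in $q'$, we get
\[
\|Au\|_p^p\ll1+\int|\det S_{\xi''\xi''}|^{2-p}\,dq'\,d\xi''\ll1,
\]
as required.
\end{proof}

We obtain the following counterpart of (\ref{stade}) for higher powers.

\begin{thm}\label{mellin}
For $2\le p<2+\kappa$ and fixed $s_1,\dots,s_{n-1}>0$, we have
\[
\int_{(\R_+)^{n-1}}|\Wh(y)|^p\prod_iy_i^{s_i}\,d^\times y
\asymp T^{s_1+\dots+s_{n-1}}\prod_{j<k}|\Gamma_\R(a_j-a_k)|^p .
\]
\end{thm}

\begin{proof}
The lower bound follows from Proposition \ref{basic} (3) and H\"older's inequality. For the
upper bound, we sum over a tiling by unit boxes. We use Proposition \ref{local} when
$\max y_i^0\le C_0T$, and Proposition \ref{basic} (2) otherwise. We then apply Proposition
\ref{basic} (1) with $s$ small.
\end{proof}

\section{$L^p$ norms of cusp forms on $GL_n$}

In this section, we prove (\ref{intro}). We assume that $n\ge21$.

\subsection{Cusp forms on Siegel sets}

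Let $\mathcal H=GL_n(\R)/O(n)\R^\times$. Its points have Iwasawa coordinates $g=xy$, with
$x\in X$ and $y=y(g)$, and its invariant measure is $dg=dx\,\delta(y)^{-1}d^\times y$. Let
$\phi$ be a Hecke--Maass cusp form on $GL_n(\Z)\bs\mathcal H$, with parameter $a=iT\mu$ and
$\|\phi\|_2=1$. For a vector $m$ of $n-1$ positive integers, regarded as a diagonal matrix in
the same way as $y$, we have
\begin{align}\label{coef}
\int_{X(\Z)\bs X}\phi(xg)\,e^{-2\pi i\sum m_ix_{i,i+1}}\,dx
=\rho\,\lambda(m)\,\delta(m)^{-1/2}\,W_a(mg),
\end{align}
where $\lambda(m)$ is the Hecke eigenvalue. The Rankin--Selberg method and (\ref{stade}) give
$|\rho|^2L(1,\phi,\Ad)\prod_{j,k}\Gamma_\R(1+a_j-a_k)\asymp1$; see \cite{Go} and \cite{BT}.
Hence
\begin{align}\label{V}
V:=|\rho|^2G_a^2\asymp T^{-N}L(1,\phi,\Ad)^{-1}\gg T^{-N-\eps},
\end{align}
the last step by the bound $L(1,\phi,\Ad)\ll T^\eps$ of Li \cite{Li}.

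Write $i^*=\min(i,n-i)$. By \cite{JS}, the Satake parameters at a prime $\ell$ have absolute
value between $\ell^{-1/2}$ and $\ell^{1/2}$. Their product is $1$, so
\begin{align}\label{hecke}
\lambda(m)\ll\prod_im_i^{i^*/2+\eps}.
\end{align}

For a unit box $B$, let $\Sg(B)=\{xy:\ |x_{ik}|\le1/2\ (i<k),\ y\in B\}$, and define $\Sg(2B)$
similarly. We consider only the boxes of a fixed tiling that meet the set where all
$y_i\ge\sqrt3/2$. By reduction theory, the sets $\Sg(B)$ cover $GL_n(\Z)\bs\mathcal H$, and the
sets $\Sg(2B)$ do so with bounded multiplicity. We put
\[
M(B)=\int_{\Sg(2B)}|\phi|^2\,dg,\qquad b_i=\max(1,T/y_i^0),\qquad R=\prod_ib_i^{\,i^*}.
\]
The number $R$ measures how far $B$ lies below the point $(T,\dots,T)$. We also write
$\delta_T=\delta(T,\dots,T)=T^{(n^3-n)/6}$.

\begin{lem}\label{sob}
\begin{itemize}
\item[(1)] On $\Sg(B)$ we have $|\phi|^2\ll T^nR^2\delta(y^0)M(B)$.
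\item[(2)] Let $U'$ be an abelian normal subgroup of $X$ that is generated by root subgroups.
Suppose that $t_i/t_k\gg Z$ on $B$ for each root $(i,k)$ of $U'$. Then, on $\Sg(B)$ and for all
large $A$,
\[
\phi(g)-\int_{U'(\Z)\bs U'}\phi(ug)\,du\ll(T/Z)^A\,T^nR\,\delta(y^0)^{1/2}.
\]
\end{itemize}
\end{lem}

\begin{proof}
By the interior elliptic estimate, $|\phi(g)|^2$ is $\ll T^{N+n-1}$ times the integral of
$|\phi|^2$ over the ball of radius $1/T$ about $g$. This ball maps to $X(\Z)\bs\mathcal H$ with
multiplicity $\ll\prod_{i<k}(1+t_i/(Tt_k))$. So
\[
|\phi(g)|^2\ll T^{n-1}\delta(y^0)M(B)\prod_{i<k}(1+Tt_k/t_i).
\]
We have $1+Tt_k/t_i\ll b_l$ whenever $i\le l<k$. Take $l=\lfloor(i+k)/2\rfloor$. Each $l$ then
arises from at most $2l^*$ pairs, and (1) follows.

The same argument bounds the left invariant derivatives of $\phi$ of order $A$, with an extra
factor of $T^A$. Each derivative of $\phi(ug)$ in a coordinate of $u$ is a combination of such
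derivatives with coefficients $O(1/Z)$. Since $M(B)\ll1$, we get (2) by expanding in a Fourier
series on $U'(\Z)\bs U'$.
\end{proof}

Let $U_j$ be the unipotent radical of the standard parabolic subgroup of type $(j,n-j)$. If
$Y=\max_i y_i^0=y_j^0$ exceeds $T^{1+\eps}$, then part (2) with $U'=U_j$, together with
cuspidality, gives $\phi\ll Y^{-A}$ on $\Sg(B)$ for every $A$. Such boxes are negligible, and we
discard them. There remain $O(T^\eps)$ boxes.

\subsection{A two-sided Fourier expansion}

Let $2\le j\le n-2$. Let $U_j'$ be the subgroup of $U_j$ on which $x_{j,j+1}=0$, and put
\[
\phi_j(g)=\int_{U_j'(\Z)\bs U_j'}\phi(ug)\,du .
\]
Let $\Gamma_j$ be the group of matrices
$\left(\begin{smallmatrix}\gamma_1&*\\0&\gamma_2\end{smallmatrix}\right)\in GL_n(\Z)$ in which
$\gamma_1\in GL_j(\Z)$ has last row $\pm(0,\dots,0,1)$, and $\gamma_2$ has first column
${}^t(1,0,\dots,0)$. The three functions
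\[
y_j,\qquad D_1(y)=\prod_{i<j}y_i^{i},\qquad D_2(y)=\prod_{i>j}y_i^{n-i}
\]
of $y=y(g)$ are invariant under $\Gamma_j$ and under $X$.

\begin{prop}\label{fourier}
We have
\begin{align}\label{exp}
\phi_j(g)=\rho\sum_{\gamma\in X(\Z)\bs\Gamma_j}\sum_m
\lambda(m)\,\delta(m)^{-1/2}\,W_a(m\gamma g).
\end{align}
Moreover, for any function $F\ge0$ of $(y_j,D_1,D_2)$,
\begin{align}\label{pars}
\int_{\Gamma_j\bs\mathcal H}|\phi_j|^2F\,dg
=|\rho|^2\sum_m|\lambda(m)|^2\int|\Wh(my)|^2F\,d^\times y .
\end{align}
\end{prop}

\begin{proof}
Expand $\phi_j$ along $U_j/U_j'\cong\R$. The constant term vanishes, and the signs in
$\Gamma_j$ exchange the positive and negative frequencies. Each nonconstant term is invariant
under the two mirabolic groups in which $\gamma_1$ (with the sign $+$) and $\gamma_2$ vary.

Each such term is also cuspidal for both of these groups. Indeed, its integral over the
unipotent radical of a standard maximal parabolic subgroup of $GL_j$ or $GL_{n-j}$ contains the
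constant term of $\phi$ along some $U_i$ with $i\ne j$. We may therefore apply the expansion of
Piatetski-Shapiro and Shalika (cf.\ \cite{Go}), by columns in $GL_j$ and by rows in $GL_{n-j}$.
With (\ref{coef}), this gives (\ref{exp}). Each step is a Fourier expansion on a torus along
which $F$ is constant. Parseval's identity and unfolding, applied at each step, give
(\ref{pars}).
\end{proof}

Now fix $B$, and let $n/3\le j\le2n/3$. Let $\mathcal D$ be the set of $y$ for which
$(y_j,D_1,D_2)$ takes a value that it attains on $2B$. Call a pair $(y,m)$, with
$y\in\mathcal D$, {\it essential} if $m_iy_i\le C_0T$ for all $i$. For $g\in\Sg(2B)$, call a
term of (\ref{exp}) essential if the pair $(y(\gamma g),m)$ is.

\begin{lem}\label{count}
\begin{itemize}
\item[(1)] Only $O(R^3)$ vectors $m$ occur in essential pairs. For such pairs,
\[
\lambda(m)\ll R^2,\qquad m_iy_i\ge T^{-O(1)},\qquad \delta(y)\ll T^\eps\delta_TR^{-n/3}.
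\]
\item[(2)] The terms that are not essential contribute $O(T^{-A}V^{1/2})$ to $(\ref{exp})$ on
$\Sg(2B)$. They contribute $O(T^{-A}V)$ to $(\ref{pars})$, when $F$ is the characteristic
function of $\mathcal D$.
\item[(3)] If $R\le T^4$, then $(\ref{exp})$ has $O(R^{63})$ essential terms at each
$g\in\Sg(2B)$.
\end{itemize}
\end{lem}

\begin{proof}
Put $I=y_jD_1D_2$. We have $i\le2i^*$ for $i<j$, and $n-i\le2i^*$ for $i>j$. So $I(b)\le R^2$.
Suppose that $y\in\mathcal D$ and $\max m_iy_i\le Y$, where $Y\ge T$. Since
$I(y)\gg I(T,\dots,T)/I(b)$ and $R\le T^{O(1)}$, we find that
\begin{align}\label{mbound}
I(m)\ll(Y/T)^{n^2}R^2,\qquad m_j\ll b_jY/T,\qquad m_iy_i\ge Y^{-O(1)} .
\end{align}
Take $Y=C_0T$. Then the number of $m$ is $O(R^{2+\eps})$, and (\ref{hecke}) gives
$\lambda(m)\ll I(m)^{1/2+\eps}m_j^{j^*/2}\ll R^2$. Further, the numbers $b_i'=C_0T/y_i$ are at
least $1$, so
\[
\delta(b')\ge\bigl(D_1(b')D_2(b')(b_j')^{j^*}\bigr)^{n/3}
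\gg T^{-\eps}\bigl(D_1(b)D_2(b)b_j^{j^*}\bigr)^{n/3}\ge T^{-\eps}R^{n/3}.
\]
This proves (1).

We next count the $\gamma$ for which every coordinate of $y(\gamma g)$ is at most $Y$. Up to a
bounded number of signs, $\gamma_1$ is determined by the flag
$L_j\subset\dots\subset L_1=\Z^j$, where $L_k$ is spanned by rows $k,\dots,j$ of $\gamma_1$.
Let $g_1$ be the upper left $j\times j$ block of $g=xy$. Let $t_k'$ be the diagonal Iwasawa
coordinates of $\gamma_1g_1$, so that $t_j'=t_j$ and $t_k'\le Yt_{k+1}'$. The lattice $L_kg_1$
has covolume
\[
t_k'\cdots t_j'\ll(Y/T)^{n^2}D_1(b)\,t_k\cdots t_j .
\]
Because $x$ is bounded and all $y_i\gg1$, this covolume is $\gg t_k\cdots t_j$ times the largest
Pl\"ucker coordinate of $L_k$. So all Pl\"ucker coordinates are $\ll(Y/T)^{n^2}D_1(b)$. The
corresponding statement for $\gamma_2$, with $D_2$ in place of $D_1$, follows by taking inverse
transposes and reversing the order of the coordinates.

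In particular, the number of pairs $(\gamma,m)$ with $\max m_iy_i(\gamma g)\le Y$ is
$Y^{O(1)}$. Part (2) now follows from (\ref{mbound}) and Proposition \ref{basic} (1) and (2), on
summing over dyadic $Y\ge C_0T$.

Finally, let $Y=C_0T$ and $R\le T^4$. Suppose that $k$ is the largest index for which $L_k$ is
not spanned by the last $j-k+1$ standard basis vectors. Then $t_{k+1}'=t_{k+1}$, and row $k$ of
$\gamma_1$ has a nonzero entry to the left of column $k$. Hence
\[
y_{k-1}y_kt_{k+1}=t_{k-1}\ll t_k'\le C_0Tt_{k+1},
\]
and so $b_{k-1}b_k\gg T$. This gives $R\gg T^{\min(k-1,n-k)}$, which forces $k\le5$. Thus
$\gamma_1$ is determined, up to signs, by a flag in $\Z^5$. Such a flag has $30$ Pl\"ucker
coordinates. The same is true of $\gamma_2$, so the number of $\gamma$ is
$\ll(D_1(b)D_2(b))^{30}\le R^{60}$. With (1), this proves (3).
\end{proof}

\subsection{The norms}

We can now prove our main result. No attempt has been made to optimize the constant $C$.

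\begin{thm}\label{main}
There is an absolute constant $C$ with the following property. Let $\Omega\subset\mathcal S$ be
a compact set of $\kappa$-nondegenerate points, where $0<\kappa\le1$, and let
$2+C/n\le p\le2+\kappa$. Let $\phi$ be a Hecke--Maass cusp form for $GL_n(\Z)$ with
$\|\phi\|_2=1$ and with parameter $iT\mu$, where $\mu\in\Omega$. Then
\[
T^{e_n(p)}\ll L(1,\phi,\Ad)^{1/2}\,\|\phi\|_p\ll T^{e_n(p)+\eps}.
\]
We may take $\kappa=1/(2\sqrt n)$ if $\Omega$ avoids the algebraic subset of Proposition
$\ref{generic}$, and $\kappa=1$ if $\Omega$ lies in the open set of Proposition $\ref{lac}$.
\end{thm}

\begin{proof}
We take $C=1200$, and put $\theta=1/2-1/p$. Since $p\le3$, we have $200/n\le\theta\le1/6$. By
(\ref{V}), we must show that
\[
\delta_T^{\theta}V^{1/2}\ll\|\phi\|_p\ll T^\eps\delta_T^{\theta}V^{1/2}.
\]

For the lower bound, we use (\ref{coef}) with $m=(1,\dots,1)$, H\"older's inequality, and
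Proposition \ref{basic} (3):
\[
\|\phi\|_p^p\gg\int_{T/C_1\le y_i\le C_1T}|\rho\Wh(y)|^p\,\delta(y)^{p/2-1}\,d^\times y
\gg\delta_T^{p\theta}V^{p/2}.
\]

For the upper bound, it suffices to treat a single box $B$. Call an index $j$ {\it good} if
$n/3\le j\le2n/3$ and $y_j^0\min(y_{j-1}^0,y_{j+1}^0)\ge T^{3/2}$. If $j$ is good, then
$\phi=\phi_j+O(T^{-A})$ on $\Sg(2B)$, by Lemma \ref{sob} (2).

If there is no good index, then $b_{j-1}b_jb_{j+1}\ge T^{1/2}$ for all $j$ between $n/3$ and
$2n/3$. There are at least $n/4$ such $j$, and each index $i$ involved has $i^*\ge n/4$. So in
this case $R\ge T^{n^2/100}$.

\medskip\noindent{\bf Claim.} {\it We have $M(B)\ll T^\eps R^{50}V$.}

\medskip\noindent{\it Proof of Claim.}
If there is no good index, then $M(B)\ll1\ll T^{N+\eps}V\le T^\eps R^{50}V$, by (\ref{V}). If
$j$ is good, we apply (\ref{pars}) to the characteristic function of $\mathcal D$. By Lemma
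\ref{count}, only the essential pairs matter, and for these $my$ lies in a union of $O(T^\eps)$
unit boxes on which $D\ge T^{-O(1)}$. On each such box, $\Wh$ has $L^2$ norm $\ll T^\eps G_a$,
by Proposition \ref{basic} (1). So $M(B)\ll T^\eps R^7V$, and the claim is proved.

\medskip
Suppose first that $R>T^4$. We have $T^n\le R^{n/4}$. Also
$\delta(y^0)\ll T^\eps\delta_TR^{-n/2}$, because $i(n-i)\ge i^*n/2$. Interpolating between
Lemma \ref{sob} (1) and the $L^2$ norm, we get
\[
\|\phi\|_{L^p(\Sg(B))}\ll\bigl(T^nR^2\delta(y^0)\bigr)^\theta M(B)^{1/2}
\ll T^\eps\delta_T^\theta V^{1/2}R^{25+2\theta-\theta n/4}.
\]
The exponent of $R$ is negative, so this is acceptable.

Now suppose that $R\le T^4$. Then there is a good index $j$, and we may replace $\phi$ by the
sum $\phi'$ of the essential terms in (\ref{exp}). We apply H\"older's inequality to this sum,
using Lemma \ref{count} (3), and then unfold the sum over $\gamma$:
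\[
\int_{\Sg(B)}|\phi'|^p\,dg\ll R^{63(p-1)}\sum_m|\rho\lambda(m)|^p
\int_{(y,m)\ {\rm essential}}|\Wh(my)|^p\,\delta(y)^{p\theta}\,d^\times y .
\]
By Propositions \ref{local} and \ref{basic} (1), the $L^p$ norm of $\Wh$ is $\ll T^\eps G_a$ on
each of the $O(T^\eps)$ unit boxes that occur. So Lemma \ref{count} (1) yields
\[
\|\phi'\|_{L^p(\Sg(B))}\ll T^\eps\delta_T^\theta V^{1/2}R^{65-\theta n/3}.
\]
The exponent of $R$ is again negative, and the proof is complete.
\end{proof}

For almost all forms, the adjoint $L$-value can be removed.

\begin{cor}\label{density}
Order the Hecke--Maass cusp forms for $GL_n(\Z)$ by their Laplace eigenvalues, and fix $\eps>0$.
The inequalities
\[
T^{e_n(p)-\eps}\le\|\phi\|_p\le T^{e_n(p)+\eps}
\]
hold for a set of forms of density one, if $2+C/n\le p\le2+1/(2\sqrt n)$. They hold for a set of
positive lower density, if $2+C/n\le p\le3$.
\end{cor}

\begin{proof}
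By Weyl's law (\cite{LV}, \cite{MT}), the number of forms with $T\le T_0$ is asymptotic to a
constant times $T_0^{N+n-1}$. Moreover, the directions of their parameters are equidistributed
in $\mathcal S$, for a density proportional to $\prod_{j<k}(\mu_j-\mu_k)$. We also know that
$L(1,\phi,\Ad)\ll T^\eps$. In view of Theorem \ref{main} and (\ref{V}), it is therefore enough to
prove that
\[
\sum_\phi V_\phi\ll T_0^{n-1},
\]
the sum being over the forms with $T_0\le T\le2T_0$ and $\mu\in\Omega$.

Let $\chi$ be a fixed smooth, compactly supported function of the $\log(y_i/T_0)$, equal to $1$
where $T_0/C_1\le y_i\le2C_1T_0$. Put $f_\phi=\chi\rho\Wh$. Then $\|f_\phi\|_2^2\gg V_\phi$, by
Proposition \ref{basic} (3). Also $\|\nabla f_\phi\|_2^2\ll T_0^2V_\phi$, by (\ref{casimir}) and
Proposition \ref{basic} (1). Expand $f_\phi$ in a Fourier series on a large fixed torus. The
frequencies of size $O(T_0)$ then carry $L^2$ mass $\gg V_\phi$, and there are $O(T_0^{n-1})$ of
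them. By (\ref{coef}), each Fourier coefficient is the value at $\phi$ of a linear functional of
norm $O(1)$ on $L^2(GL_n(\Z)\bs\mathcal H)$. Bessel's inequality gives the desired bound.
\end{proof}

\renewcommand{\thesection}{\Alph{section}}
\setcounter{section}{1}
\setcounter{thm}{0}
\section*{Appendix: Widely separated parameters}

In this appendix, we show that the rank inequality holds with $\kappa=1$ when the gaps between
the $\mu_j$ decrease rapidly. The reason is that, in the limit, the Hessian of each eigenvalue
has rank at most one.

\begin{prop}\label{lac}
There is an $\eta_n>0$ such that every $\mu\in\mathcal S$ with
\[
\mu_{j+1}-\mu_n<\eta_n(\mu_j-\mu_n)\qquad(1\le j\le n-1)
\]
is $1$-nondegenerate.
\end{prop}

\begin{proof}
Suppose not. By Lemma \ref{blocks}, there is a sequence of Jacobi matrices $J$ of a fixed size
$l$, with eigenvalues $E_1>\dots>E_l\ge0$ and $E_{i+1}/E_i\to0$, together with subspaces
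$K\subset K_z$ of a fixed dimension $d$ for which $\rk(K)<d$. We may assume that the eigenvectors
$v_i$ converge to vectors $\bar v_i$, and that $K$ converges to a subspace $\bar K$.

Regard $s\in\R^l$ as a diagonal matrix. For $i<l$, second order perturbation theory gives
\[
\frac{E_i}2\Hess E_i(s,s)=\sum_{k\ne i}\frac{E_i}{E_i-E_k}\langle v_i,sv_k\rangle^2
\ \longrightarrow\ B_i(s):=\sum_{k>i}\langle\bar v_i,s\bar v_k\rangle^2 .
\]

\medskip\noindent{\bf Claim.} {\it Each quadratic form $B_i$ has rank at most one.}

\medskip\noindent{\it Proof of Claim.}
We use induction on $l$. The limit of $J/E_1$ is $\bar v_1{}^t\bar v_1$, and it is tridiagonal.
So if $r$ is the first index with $\bar v_1(r)\ne0$, then $\bar v_1$ is supported in $\{r,r+1\}$.
Hence $B_1$ is a multiple of $(s_r-s_{r+1})^2$, or is zero if $r=l$.

Let $e_1,\dots,e_l$ be the standard basis. Choose an orthonormal basis $e_1',\dots,e_{l-1}'$ of
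$v_1^\perp$ with $e_k'\in{\rm span}(e_1,\dots,e_{k+1})$. No coordinate of $v_1$ vanishes, so with
suitable signs the restriction of $J$ to $v_1^\perp$ is a Jacobi matrix in this basis.

Let $k<r$. Let $J^{(k)}$ be the upper left $k\times k$ block of $J$, and let $v^{(k)}$ consist of
the first $k$ coordinates of $v_1$. Then
\[
(E_1-J^{(k)})\,v^{(k)}=J_{k,k+1}\,v_1(k+1)\,e_k ,
\]
and both $J^{(k)}$ and $J_{k,k+1}$ are $o(E_1)$. So the direction of $v^{(k)}$ tends to that of
$e_k$, and $|v^{(k)}|=o(|v_1(k+1)|)$. Now $e_k'$ lies in the span of $v^{(k)}$ and $e_{k+1}$, and
it is orthogonal to $v_1$. Therefore $e_k'\to\pm e_k$. It follows that $e_r'$ tends to a vector in
the span of $e_r$ and $e_{r+1}$, and that $e_k'\to\pm e_{k+1}$ for $k>r$.

The limits of the $e_k'$ thus have disjoint supports. In this limiting basis, the compression of
$s$ to $\bar v_1^\perp$ is a diagonal matrix that depends linearly on $s$. The induction
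hypothesis now applies to $B_2,\dots,B_{l-1}$, and the claim is proved.

\medskip
For $s\in\bar K$, we have $\langle\bar v_i,s\bar v_i\rangle=0$ for all $i$. So
$\sum_iB_i(s)=|s|^2/2$ on $\bar K$. Each $B_i$ is the square of a linear form, and $d$ of these
linear forms must therefore be independent on $\bar K$. Their squares are independent as well.
Hence $\rk(K)\ge d$ far along the sequence, which is a contradiction.
\end{proof}

\end{document}
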